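\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\voct}{{v_{\rm oct}}}
\newcommand{\vtet}{{v_{\rm tet}}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\bdy}{\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Gaussian fluctuations for volumes of random alternating links}
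\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hyperbolic volume of a random prime alternating diagram grows linearly with the crossing number, and its fluctuations were conjectured to have a skewed limiting distribution. We show that the limit exists but is Gaussian. The proof rests on a lower volume bound for pieces of an alternating diagram, which makes volume additive up to an error much smaller than the fluctuations.
\end{abstract}

\maketitle

\section{Introduction}

An alternating diagram determines the hyperbolic volume of its link up to a bounded factor \cite{lackenby}, but sharper estimates are available only for special families. For example, Champanerkar, Kofman and Purcell \cite{ckp} found the asymptotic volume of links that agree with the square weave outside a small boundary, by cutting along both checkerboard surfaces. In this paper, we determine how the volume of a \emph{typical} alternating link is distributed.

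Throughout, a \emph{diagram} is a prime, reduced, alternating diagram on $S^2$. By Menasco \cite{menasco}, its link is hyperbolic unless it is the standard diagram of a $(2,n)$--torus link. We write $\vol(D)$ for the volume, and set it to zero in the torus case. Let $\Vol_n$ be the volume of a diagram chosen uniformly among rooted diagrams with $n$ crossings, where a root is an oriented edge.

Obeidin \cite{obeidin} proved that $\E\Vol_n$ lies between two increasing linear functions of $n$. In his experiments the mean is about $2.5\,n$, and the skewness stays near $-0.05$ from $300$ to $1100$ crossings. This led him to two conjectures.

\begin{conjecture}[Obeidin \cite{obeidin}]\label{conj}
{\rm (a)} $\E\Vol_n/n$ converges.

{\rm (b)} The normalized distribution of $\Vol_n$ converges to a skewed limiting distribution.
\end{conjecture}

Our main result is a central limit theorem.

\begin{theorem}\label{thm:clt}
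There are constants $\mu,\sigma>0$ such that, for every $\varepsilon>0$,
\[ \E\Vol_n=\mu n+O(n^{1/4+\varepsilon}),\qquad \Var\,\Vol_n=\sigma^2n+O(n^{3/4+\varepsilon}). \]
Moreover, $(\Vol_n-\mu n)/(\sigma\sqrt n)$ converges to a standard Gaussian, in distribution and with all moments.
\end{theorem}

In particular, the skewness tends to zero. So Conjecture~\ref{conj}(b) is false, while (a) holds with an error term.

\subsection{Cutting a diagram into pieces}

The dual of the projection graph of $D$ is a quadrangulation $Q$ of the sphere. Its vertices are the faces of $D$, checkerboard colored red and blue, and its quadrilaterals are the crossings. A diagram is prime and reduced exactly when $Q$ is simple. The coloring determines the crossings by a fixed convention, and exchanging colors mirrors the link.

\begin{define}\label{def:convex}
A set $H$ of vertices of $Q$ is \emph{convex} if it contains every vertex that has two neighbors in $H$. Let $S(H)$ be the set of crossings whose four faces lie in $H$. A \emph{copy} of $H$ in a diagram $D'$ is an embedding in $Q'$ of the union of the quadrilaterals that meet $H$, preserving orientation and colors.
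\end{define}

Straightening D.~Thurston's octahedra assigns a signed volume $o_D(s)$ to each crossing $s$ of a hyperbolic diagram (see Section~\ref{sec:complex}). With $\vtet$ the volume of the regular ideal tetrahedron,
\begin{equation}\label{eq:oct}
\sum_s o_D(s)=\vol(D),\qquad |o_D(s)|\le 4\vtet .
\end{equation}
The following bound says that convex pieces of $D$ carry nearly as much volume in $D$ as they can carry in any other diagram.

\begin{theorem}\label{thm:pieces}
Let $D$ be a hyperbolic diagram with $n$ crossings. Let $H_1,\dots,H_r$ be disjoint convex sets with no edges between them, and let $k\ge1$ be the number of crossings that lie in no $S(H_i)$. If $f_i$ is a copy of $H_i$ in a hyperbolic diagram $D_i$, then
\[ \vol(D)\ \ge\ \sum_i\sum_{s\in S(H_i)}o_{D_i}(f_i(s))\ -\ Ck\log n, \]
where $C$ is a universal constant.
\end{theorem}

We will cut a random diagram into four independent random diagrams, and find convex sets that avoid the cuts and miss only $n^{1/4+o(1)}$ crossings. Theorem~\ref{thm:pieces} then gives a recursion for $\Vol_n$ whose error is much smaller than $\sqrt n$.

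We do not compute $\mu$ or $\sigma$, and our methods leave open the following.

\begin{question}
Does Theorem~\ref{thm:clt} hold for random alternating diagrams with one component? Does it hold for the simplicial volume of diagrams with random crossing signs?
\end{question}

\subsection{Earlier work}

The plan of Theorem~\ref{thm:pieces} comes from \cite{ckp}: use both checkerboard surfaces at once to get a right-angled structure, and then bound volume from below, losing only a boundary term. The ``double guts'' argument of \cite{ckp}, based on \cite{AST}, is asymptotically sharp when both surfaces are nearly totally geodesic, as for the square weave and the triaxial link \cite{ckp2}. To avoid that restriction, we use the right angles only combinatorially, to find convex subgroups, and we measure each piece in its own covering space. Lemma~\ref{lem:grid} is modeled on the analysis of normal squares in \cite{lackenby,ckp}.

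The volume estimates use Gromov--Thurston smearing \cite{thurston}, Whitney's chain map \cite{whitney} and Thurston's stretch maps \cite{stretch}. The logarithm in Lemma~\ref{lem:surface} is analogous to the bounds on volume by distance in Teichm\"uller space in \cite{brock,KM}. The probabilistic arguments use Schaeffer's bijection \cite{schaeffer}, Aldous's splitting of a tree at a random branch point \cite{aldous}, and the contraction method \cite{NR}.

In other models, Viaggi \cite{viaggi} proved a law of large numbers for volumes of random mapping tori and Heegaard splittings, and Baker et al.\ \cite{baker} proved a central limit theorem for signatures of 2--bridge knots. See \cite{EZ} for a survey of random knots.

\subsection{Organization}
In Section~\ref{sec:complex}, we describe the square complex of a diagram. In Section~\ref{sec:lengths}, we bound the lengths of crossing arcs. Section~\ref{sec:volume} contains the proof of Theorem~\ref{thm:pieces}. We apply it to random diagrams in Section~\ref{sec:random}, and prove Theorem~\ref{thm:clt} in Section~\ref{sec:clt}. The letter $C$ denotes universal constants, which may change from line to line.

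\section{The square complex of a diagram}\label{sec:complex}

In this section, we show that convex sets of faces give geometrically convex subspaces of a spine of the link complement. In Sections~\ref{sec:complex}--\ref{sec:volume}, $D$ is a hyperbolic diagram with $n$ crossings and complement $M=\HH^3/\Gamma$.

The two checkerboard surfaces cut $M$ into two ideal polyhedra \cite{polyhedra}. The edges are the crossing arcs, and each has valence four. The dual complex $Y$, called the Dehn complex, has a top and a bottom vertex, an edge for each face of $D$, and a square for each crossing. We label the cells of the universal cover $\tY$ by these faces and crossings. The following facts are standard; see \cite{polyhedra,wise} and \cite[II.5]{BH}.

\begin{enumerate}
\item[(Y1)] The link of every vertex is $Q$, so with unit squares $\tY$ is CAT(0). The squares along an edge labeled $a$ correspond to the quadrilaterals at $a$. Such a square gives the link edge $ax$ at one end and $ax'$ at the other, where $x'$ is the next neighbor of $a$ after $x$. The direction of this rotation depends only on the color of $a$ and on whether the first end is top or bottom.
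\item[(Y2)] For each cusp point $p$, the squares dual to the arcs ending at $p$ form a square grid $E_p$. Its link at a vertex $u$ is the boundary of a quadrilateral $s(u,p)$, and every pair $(u,s)$ arises from exactly one $p$. Two opposite squares of $E_p$ at $u$ are labeled $s(u,p)$, and the meridian at $p$ takes one to the other. The boundary of a quadrilateral has no chords, so $E_p$ is an embedded convex flat.
\item[(Y3)] The two cones from cusp points to the square labeled $s$ form an octahedron $O_s$. We cut it into four tetrahedra along the diagonal joining its top vertices. Then $\sum_sO_s$ is a fundamental cycle of $M$ with its cusps coned off.
\end{enumerate}

Place the vertices of $\tY$ equivariantly in $\overline{\HH}{}^3$, in any fixed way, and let $o_D(s)$ be the signed volume of the straightened $O_s$. This gives \eqref{eq:oct}.

For a nonempty convex set $H$, let $Y_H\subset Y$ consist of the edges labeled in $H$ and the squares labeled in $S(H)$. Let $\Gamma_H=\pi_1Y_H$.

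\begin{lemma}\label{lem:convex}
The complex $Y_H$ is a deformation retract of a locally convex subspace $Z_H\subset Y$. In particular, $Y_H$ is aspherical, $\Gamma_H$ injects in $\Gamma$, and each lift of $Z_H$ is convex in $\tY$.
\end{lemma}

\begin{proof}
If a square has two opposite edges labeled in $H$, then all four are, by convexity. To form $Z_H$, for each square with exactly two such edges, add the triangle that they span.

Local convexity need only be checked at a vertex. There the link of $Z_H$ is the subgraph of $Q$ induced by $H$, together with some half-edges of length $\pi/4$ attached to vertices of $H$. Consider a geodesic in the link of $Y$, of length less than $\pi$, that leaves this set and returns to it. It passes through a vertex outside $H$. It cannot pass through two, since that takes length at least $\pi/4+\pi/2+\pi/4$. So it passes through a single vertex outside $H$, and this vertex has two neighbors in $H$, a contradiction. The last statement follows from \cite[II.4.14]{BH}.
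\end{proof}

\begin{lemma}\label{lem:cyclic}
Let $H,H'$ be convex, and either equal or disjoint with no edges between them. If $\tZ\neq\tZ'$ are lifts of $Z_H$ and $Z_{H'}$, then their common stabilizer $K$ is trivial or cyclic.
\end{lemma}

\begin{proof}
If the lifts meet, then $H\ne H'$, and their intersection is convex and consists of vertices. So it is one vertex, and $K$ is trivial.

Otherwise they are at distance $w>0$. The distance is attained because $\tY$ is proper and cocompact. The set $W$ of points of $\tZ$ at distance $w$ from $\tZ'$ is convex and $K$--invariant, and $W\times[0,w]$ embeds isometrically in $\tY$ by \cite[II.2.12]{BH}. Since $\tY$ is 2--dimensional, $W$ is a tree.

Suppose $W$ has a branch point $t$. Then $\{t\}\times(0,w)$ consists of non-manifold points, so it lies in the 1--skeleton. It meets $\tZ$ only in the limit $t$, so $t$ is a vertex and the segment starts along an edge with label $c\notin H$. The branches of $W$ leave $t$ at angle $\pi/2$ to this edge. Hence they start along edges of $\tZ$ whose labels are neighbors of $c$, contradicting convexity of $H$. So $W$ is a subset of a line, on which $K$ acts freely and discretely.
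\end{proof}

Fix a lift $\tY_H$ with stabilizer $\Gamma_H$. Let $\CC_H$ be the set of cusp points $p$ such that $E_p$ contains an edge of $\tY_H$. By Lemma~\ref{lem:convex}, these edges form a connected subgraph of $E_p$.

A copy $f$ of $H$ in a hyperbolic diagram $D'$ gives a cellular map $Y_H\to Y'$, and so an equivariant map $\tY_H\to\tY'$. By (Y1), the crossing $s(u,p)$ moves one step around the face $a$ when $u$ moves along an edge labeled $a$. This rule is preserved by $f$ for $a\in H$. Thus $E_p\cap\tY_H$ maps into a well-defined flat of $\tY'$. We obtain an equivariant map from $\CC_H$ to the cusp points of $D'$, under which $O_s$ goes to $O_{f(s)}$ for $s\in S(H)$.

\section{Lengths of crossing arcs}\label{sec:lengths}

In this section, we prove the one geometric estimate on the polyhedra that we need. Let $B_p$ be the horoball at $p$ on whose boundary the meridian has length $1$. By Shimizu's lemma, these horoballs have disjoint interiors.

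\begin{prop}\label{prop:lengths}
If $p$ and $q$ are ideal vertices of the same polyhedron in $\HH^3$, or of two adjacent polyhedra, then $d(B_p,B_q)\le Cn^2$.
\end{prop}

Call a crossing \emph{inner} if two opposite faces at it are bigons. Call it \emph{red-doubled} if another crossing has the same two red faces, and define \emph{blue-doubled} similarly. No crossing is both. Indeed, the two resulting closed curves would cross there and would have to meet again, at a second crossing with the same four faces. This forces $n=2$.

A \emph{grid} is a combinatorial map from a $21\times21$ block of squares to $\tY$ that is injective near each interior vertex. An interior vertex $v$ determines a 4--cycle $C_v$ in $Q$. Call $v$ \emph{peripheral} if $C_v$ bounds a quadrilateral.

\begin{lemma}\label{lem:grid}
If a grid has no peripheral vertex, then its central square is labeled by an inner crossing.
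\end{lemma}

\begin{proof}
Take the horizontal edges to be blue, and write $C_v=(a,x,b,y)$, where $a,b$ label the horizontal edges at $v$. Every step below takes place within distance seven of the center.

Let the edge labeled $b$ lead to $v'$. By (Y1), $C_{v'}$ contains the path $x'by'$, where $x',y'$ follow $x,y$ around $b$. If $x'=y$ or $y'=x$, call the edge \emph{cornered}. Then one of the two squares along it is labeled by a quadrilateral containing the path $xby$, which we call a \emph{corner} at $v$, and the other is a corner at $v'$. Otherwise call the edge \emph{crossed}. In that case $x'$ and $y'$ lie on opposite sides of $C_v$, so the fourth vertex of $C_{v'}$ is $a$. The same terms apply to vertical edges.

A horizontal and a vertical edge at $v$ cannot both be crossed, since this would give disjoint paths $ax'b$ and $xa'y$ on one side of $C_v$. So either both horizontal edges at $v$ are cornered, and we call $v$ \emph{horizontal}, or both vertical edges are, and we call $v$ \emph{vertical}. At a horizontal vertex, the corners $s_a,s_b$ at $a,b$ have the same red faces. They are distinct because $v$ is not peripheral, so they are red-doubled. Likewise, the corners on the vertical edges at a vertical vertex are blue-doubled.

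We claim that the vertical edges at a horizontal vertex $v$ are crossed. Suppose the edge labeled $x$ has a corner $s$ at $v$. The other square along this edge is labeled $s_a$ or $s_b$, say $s_b=(b,x,b',y)$. It is a corner at the next vertex $v_1$, where $C_{v_1}=(b,x,b',y_1)$. Since $s_b$ is not blue-doubled, $v_1$ is horizontal. Its corner at $b$ contains the edge $bx$ and is not $s_b$, so it is $s$. Thus $y_1$ is a vertex of $s$. But $y_1$ is adjacent to $b'$, which lies strictly on the other side of $C_v$ from $s$. Hence $y_1=y$ and $C_v$ bounds $s$, a contradiction.

By the claim and its counterpart for vertical vertices, adjacent vertices have the same type. So we may assume that all vertices near the center are horizontal. Then each vertical line there carries only two labels. Let $b_2$ label a horizontal edge of the central square, and let $b_1,b_3$ label the parallel edges below and above it. Let $\{x,y\}$ and $\{x',y'\}$ be the labels of the two vertical lines through their ends.

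If these pairs agree, then $b_2$ is a bigon. If not, then $b_1=b_3$, because $Q$ contains no $K_{3,3}$. But then the two crossings along $b_2$ are blue-doubled, and one of them is a corner at a horizontal vertex, which is impossible. So both blue faces of the central crossing are bigons.
\end{proof}

\begin{lemma}\label{lem:peel}
Let $\zeta$ be a finite cellular 2--chain in $\tY$, and suppose $\bdy\zeta$ is supported on $\beta$ edges. Then all but $C\beta$ squares in the support $S$ of $\zeta$ are centers of grids contained in $S$.
\end{lemma}

\begin{proof}
Fix a base vertex. Each square has two \emph{near} edges, at its vertex closest to the base vertex, and two \emph{far} edges. In a CAT(0) square complex, each vertex is the farthest vertex of at most one square. So each edge is a far edge of at most one square.

For an edge $e$, let $\nu(e)$ and $\phi(e)\le1$ count the squares of $S$ for which it is near and far. Then $\sum_e(\nu-\phi)=0$, and $\nu<\phi$ only on the support of $\bdy\zeta$. Hence $\sum_e(\nu-\phi)^+\le\beta$. Call $e$ \emph{regular} if $\nu=\phi=1$. When $\nu>\phi$ we have $\nu+\phi\le3(\nu-\phi)$, so at most $4\beta$ squares of $S$ have an irregular edge.

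Each square is adjacent to at most four others across regular edges. So for all but $C\beta$ squares, only regular edges are met within $22$ such steps. Crossing the near blue edge and crossing the near red edge are then invertible operations. They commute, since either composition leads from a square to the unique square whose farthest vertex is its nearest vertex. They therefore generate a grid.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lengths}]
Triangulate the faces without new vertices, collapse the bigons, and straighten. A lift of a checkerboard surface meets each convex flat $E_p$ in a connected set, so its distinct cusps are distinct cusp points. Thus the triangles are nondegenerate, and both surfaces become pleated surfaces, of total area less than $2\pi n$.

At each vertex $p$ of a triangle, its two sides cut off a horocyclic arc on $\bdy B_p$. As in \cite{agol,lackenby:word}, these arcs have total length at most $2\pi n$. Indeed, in the universal cover of a pleated surface, the horodisc whose boundary has this horocyclic length maps into $B_p$, because the pleating is 1--Lipschitz. So these horodiscs are disjoint, and the total length is the area of embedded cusps in the surfaces.

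For a crossing arc $e$, let $e^\circ$ be the geodesic segment between its two horoballs, and let $\ell(e)$ be its length. Subtract from each triangle its three horocyclic sectors. For each face $F$, this gives a 2--chain $F^\circ$ bounded by segments $e^\circ$ and horocyclic arcs. Modulo $\Gamma$, these chains have total area at most $4\pi n$.

Let $T$ be a generic totally geodesic disc of radius $1/10$. Let $\zeta$ be the 2--chain in $\tY$ whose coefficient on the square dual to $e$ is the intersection number $T\cdot e^\circ$. The number of edges in the support of $\bdy\zeta$ is at most
\[ \beta(T)=\#\Big(\bdy T\cap\bigcup F^\circ\Big)+\#\big(T\cap\text{horocyclic arcs}\big), \]
counted with multiplicity.

No grid in the support of $\zeta$ has a peripheral vertex. Otherwise, by (Y2), $T$ would meet both some $e^\circ$ and its image under the meridian at one end $p$. With $p=\infty$, these segments lie below height $1$ on vertical lines at Euclidean distance $1$, so they are more than $9/10$ apart. By Lemmas~\ref{lem:grid} and~\ref{lem:peel}, $T$ therefore meets at most $C\beta(T)$ segments $e^\circ$ that belong to non-inner crossings.

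Integrate over all discs $T$ modulo $\Gamma$, using the invariant measure. By Crofton's formula, the sum of $\ell(e)$ over non-inner crossings is at most $Cn$. The two arcs of a bigon have the same length, and the end crossings of a twist region are not inner. Thus $\ell(e)\le Cn$ for every arc. Finally, $B_p$ and $B_q$ are joined by a path made of at most $Cn$ segments $e^\circ$ and horospherical paths, each of length at most $Cn$.
\end{proof}

\section{Convex pieces and lower volume bounds}\label{sec:volume}

In this section, we prove Theorem~\ref{thm:pieces}. We first bound the volume that a piece can carry in any diagram by its unsigned volume in the cover $M_H=\HH^3/\Gamma_H$. We then show that these unsigned volumes fit into $M$ with little overlap.

Fix a convex set $H$ such that $S(H)$ omits some crossing. A \emph{$j$--chain} is a real linear combination of wedges $p_0\wedge\dots\wedge p_j$ of points of $\CC_H$, taken modulo $\Gamma_H$. We give chains the $\ell^1$ norm, and also use infinite chains of finite norm. The boundary is the antiderivation with $\bdy p=1$.

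\begin{lemma}\label{lem:H3}
Every finite 3--cycle is a boundary.
\end{lemma}

\begin{proof}
The full simplex on $\CC_H$ is contractible, and $\Gamma_H$ acts freely away from its vertices. Since $Y_H$ is an aspherical 2--complex, the third homology of our chain complex is the kernel of
\[ \bigoplus_pH_2(\Gamma_H\cap{\rm Stab}(p))\to H_2(Y_H), \]
with one summand for each orbit in $\CC_H$. If a stabilizer has rank two, then by convexity $E_p\subset\tY_H$. So an element of the kernel assigns numbers to the link components, with zero on those whose cusp torus does not lie in $Y_H$. Each square occurs twice in the cusp tori, with opposite signs. Hence the two numbers at every crossing agree. As $D$ is connected and some square is not in $Y_H$, they all vanish.
\end{proof}

Let $\varphi$ be a Lipschitz map from a manifold to the probability vectors in $\ell^1(\CC_H)$. For a $j$--dimensional domain $\Delta$, Whitney's chain is
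\[ \Phi(\Delta)=\int_\Delta\varphi\wedge(d\varphi)^j . \]
We have $\bdy(\varphi\wedge(d\varphi)^j)=(d\varphi)^j=d(\varphi\wedge(d\varphi)^{j-1})$, so $\bdy\Phi=\Phi\bdy$ by Stokes' theorem. If $\varphi$ is $C$--Lipschitz, then $\|\Phi(\Delta)\|$ is at most a constant times the $j$--volume of $\Delta$. If $\varphi$ gives barycentric coordinates on a simplex, then $\Phi$ returns that simplex.

On $\HH^3$, we define $\varphi$ by assigning to each point the $p\in\CC_H$ with $B_p$ nearest, and then averaging over unit balls. This map is equivariant and $C$--Lipschitz. It has finite support on compact sets, and it equals $p$ deep inside $B_p$. So $\Phi$ takes straight ideal simplices with vertices in $\CC_H$ to finite chains.

\begin{lemma}\label{lem:surface}
Let $w$ be a 2--cycle that is a sum of $m$ ideal triangles, each side of which has length at most $L$ between its horoballs. Then $w-\Phi(w)=\bdy y$ for a finite chain $y$ with $\|y\|\le Cm\log(2+L)$.
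\end{lemma}

\begin{proof}
Pair the cancelling sides to obtain an ideally triangulated hyperbolic surface $\Sigma_0$, of area $\pi m$, with a 1--Lipschitz map to $M_H$. It is complete because the horospheres match. Each shear coordinate is half an alternating sum of four lengths in $[0,L]$, so is at most $L$ in absolute value.

Let $\Sigma_j$ be obtained by multiplying all shears by $2^{-j}$. Thurston's stretch map along the triangulation is a 2--Lipschitz homeomorphism $g_j\colon\Sigma_{j+1}\to\Sigma_j$ \cite[Sections 2 and 4]{stretch}. Choose $J\le C\log(2+L)$, $J\geq1$, so that the shears of $\Sigma_J$ are at most $1$.

The cusps of the universal cover of $\Sigma_j$ are labeled by points of $\CC_H$. On this cover we choose an equivariant $C$--Lipschitz map $\varphi_j$, with finite support on compact sets, which equals the label near each cusp. For $j=0$, pull back $\varphi$. For $0<j<J$, average the nearest cusp over unit discs, using horocycles of length $1$. For $j=J$, use barycentric coordinates on the triangles; these can be taken $C$--Lipschitz because the shears are bounded.

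The Whitney cycle of $\varphi_0$ is $\Phi(w)$, and that of $\varphi_J$ is $w$. The maps $\varphi_j$ and $\varphi_j\circ g_j$ have the same Whitney cycle. Interpolate linearly between $\varphi_j\circ g_j$ and $\varphi_{j+1}$. The Whitney chain of the resulting map on $\Sigma_{j+1}\times[0,1]$ is finite, has norm at most $Cm$, and bounds the difference of the two cycles. Let $y$ be the sum of these $J$ chains.
\end{proof}

For an integrable function $\theta$ on $M_H$ with finite total variation $\|\nabla\theta\|$, write $\Phi(\theta)=\int\theta\,\varphi\wedge(d\varphi)^3$.

\begin{lemma}\label{lem:smear}
Let $c$ be an invariant 3--cocycle on $\CC_H$ with $|c|\le\vtet$. For $a\ge1$,
\[ c(\Phi(\theta))\le(1+Cae^{-a})\int_{M_H}|\theta|+Ca\|\nabla\theta\| . \]
\end{lemma}

\begin{proof}
For a compact geodesic simplex $\Delta$ with vertices $x_i$ and barycenter $x_\Delta$, put $\varphi(\Delta)=\bigwedge_i\varphi(x_i)$. This chain has norm at most $1$. Set $h=0$ on points, and inductively
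\[ h(\Delta)=\varphi(x_\Delta)\wedge\big(\Phi(\Delta)-\varphi(\Delta)-h(\bdy\Delta)\big). \]
Then
\begin{equation}\label{eq:homotopy}
\Phi(\Delta)=\varphi(\Delta)+h(\bdy\Delta)+\bdy h(\Delta).
\end{equation}
For a triangle with sides of length $a$, we have $\|h\|\le Ca$.

Consider the positively oriented regular tetrahedra of side $a$. Their volume $v_a$ satisfies $\vtet/v_a\le1+Cae^{-a}$ by the Schl\"afli formula, since their dihedral angle has cosine $\cosh a/(1+2\cosh a)$. Normalize the invariant measure on them so that those containing a given point have measure $1$. Multiply \eqref{eq:homotopy} by $\theta(x_\Delta)$ and integrate modulo $\Gamma_H$.

The left side gives $\Phi(\theta')$, where $\theta'$ is a radial average of $\theta$ over distances at most $a$. So $\int|\theta-\theta'|\le a\|\nabla\theta\|$. The first term on the right has norm at most $v_a^{-1}\int|\theta|$. For the second term, each regular triangle lies in two tetrahedra, which induce opposite orientations and have barycenters at bounded distance. So this term has norm at most $Ca\|\nabla\theta\|$. The last term is the boundary of a chain of finite norm, so $c$ vanishes on it.
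\end{proof}

\begin{named}{Theorem~\ref{thm:pieces}}
Let $H_1,\dots,H_r$ be disjoint convex sets with no edges between them, and let $k\ge1$ be the number of crossings of $D$ that lie in no $S(H_i)$. If $f_i$ is a copy of $H_i$ in a hyperbolic diagram $D_i$, then
\[ \vol(D)\ \ge\ \sum_i\sum_{s\in S(H_i)}o_{D_i}(f_i(s))\ -\ Ck\log n . \]
\end{named}

\begin{proof}
Discard any $H_i$ with $S(H_i)$ empty. The chain $\sum_{s\in S(H_i)}O_s$ has some number $m_i$ of boundary triangles. Each is shared with one of the $k$ remaining octahedra, so $\sum m_i\le8k$.

Move each vertex of $\tY_{H_i}$, equivariantly, to an ideal vertex of the dual polyhedron that lies in $\CC_{H_i}$. This gives a 3--chain $z_i$ on $\CC_{H_i}$. Moving vertices changes a chain by a boundary, plus a prism of three simplices over each boundary triangle. Let $c_i$ be the volume cocycle, pulled back to $\CC_{H_i}$ by $f_i$. Then
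\[ \sum_{s\in S(H_i)}o_{D_i}(f_i(s))\le c_i(z_i)+Cm_i . \]

Straighten $z_i$ in $M_{H_i}$, and let $\theta_i$ be its local degree. Then $\Phi(z_i)=\Phi(\theta_i)$ and $\|\nabla\theta_i\|\le\pi m_i$, and $\sum_i\int|\theta_i|\le4\vtet n$. By Proposition~\ref{prop:lengths} and Lemma~\ref{lem:surface}, $\bdy z_i-\Phi(\bdy z_i)=\bdy y_i$ with $\|y_i\|\le Cm_i\log n$. The chain $z_i-\Phi(z_i)-y_i$ is a finite cycle, so $c_i$ vanishes on it by Lemma~\ref{lem:H3}. Lemma~\ref{lem:smear} with $a=2\log n$ now gives
\begin{equation}\label{eq:mass}
\sum_i\sum_{s\in S(H_i)}o_{D_i}(f_i(s))\le\sum_i\int_{M_{H_i}}|\theta_i|+Ck\log n .
\end{equation}

It remains to compare the right side with $\vol(D)$. Lift the $\theta_i$ to $\HH^3$. Their translates form a locally finite family $\theta_\alpha$, indexed by the lifts $\alpha$ of the spaces $Z_{H_i}$. Put $u_\alpha=|\theta_\alpha|$ and $U=\sum_\alpha u_\alpha$, so that $\int_MU=\sum_i\int|\theta_i|$. In $M$, the chain $\sum z_i$ differs from an ideal fundamental cycle by a boundary and at most $Ck$ simplices. Hence
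\begin{equation}\label{eq:degree}
\int_M\Big|\sum_\alpha\theta_\alpha\Big|\le\vol(D)+Ck .
\end{equation}

For $\alpha\ne\beta$, let $u_{\alpha\beta}=u_\alpha u_\beta/U$, with value $0$ where $U=0$. Then
\[ \sum_{\alpha\ne\beta}u_{\alpha\beta}\ge U-\max_\alpha u_\alpha . \]
The map $(u_\alpha)\mapsto(u_{\alpha\beta})$ is 3--Lipschitz in $\ell^1$. So the functions $u_{\alpha\beta}$ have total variation at most $3\pi\sum m_i$ altogether, modulo $\Gamma$.

By Lemma~\ref{lem:cyclic}, the stabilizer $K$ of the pair $(\alpha,\beta)$ is trivial or cyclic. It fixes a point at infinity, so $\HH^3/K$ carries a unit vector field of divergence $2$. The divergence theorem gives
\[ 2\int_{\HH^3/K}u_{\alpha\beta}\le\|\nabla u_{\alpha\beta}\| . \]
Summing over the orbits of pairs, we obtain $\int_M(U-\max u_\alpha)\le Ck$. Finally,
\[ U\le\Big|\sum_\alpha\theta_\alpha\Big|+2\big(U-\max_\alpha u_\alpha\big). \]
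By \eqref{eq:degree}, $\int_MU\le\vol(D)+Ck$. Together with \eqref{eq:mass}, this proves the theorem.
\end{proof}

\section{Cutting random diagrams}\label{sec:random}

In this section, we derive a recursion for $\Vol_n$. Let $Q$ be a uniform rooted simple quadrangulation with $n$ quadrilaterals. By Tutte's formula \cite{tutte}, the number of these is
\[ a_n=\frac{2\,(3n-3)!}{n!\,(2n-1)!}\asymp\rho^{-n}n^{-5/2},\qquad\rho=\frac4{27}. \]
An event is \emph{overwhelming} if it fails with probability $O(n^{-A})$ for every $A$.

\subsection{Blossoming trees}

A \emph{blossoming tree} is a plane tree with one dangling half-edge, or \emph{stem}, at each vertex. Its contour is a cyclic word in stems and edge sides. Whenever a stem is followed by three sides, extend it to the end of the third side. This encloses a quadrilateral, and replaces those four letters by one side. When no such move remains, the leftover stems form two runs, within which consecutive stems are separated by two sides. Join each run to a new vertex, and join the two new vertices. The result is the \emph{closure} of the tree.

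\begin{theorem}[Schaeffer \cite{schaeffer}; see also \cite{ABA}]\label{thm:schaeffer}
Take a uniform blossoming tree with $n\geq2$ vertices, rooted at a stem. Its closure, rooted at the last edge with a random orientation, is a uniform rooted simple quadrangulation with $n$ quadrilaterals.
\end{theorem}

Define a \emph{height} along the contour, starting at the root, which rises by $2$ at each stem and falls by $1$ at each side. It gains $2$ in a full turn. A stem read at height $h$ is closed at the first later corner of height $h-1$, if there is one.

A tree rooted at a stem is a sequence of subtrees at the root vertex. A nonempty sequence has contour
\[ \text{side, sequence, stem, sequence, side, sequence.} \]
So these trees with $N=n-1$ edges correspond to ternary trees with $N$ nodes. Their number is $t_N=\binom{3N}{N}/(2N+1)$. If a sequence starts at height $h$, then it ends at height $h$, and its three subsequences start at heights $h-1$, $h+1$ and $h$. This assigns a height to each node. The uniform ternary tree is the Galton--Watson tree in which each position holds a node with probability $1/3$, conditioned on an event of probability $\asymp N^{-3/2}$.

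\begin{lemma}\label{lem:growth}
The following events are overwhelming.
\begin{enumerate}
\item All heights are at most $n^{1/4}\log^2n$ in absolute value.
\item For all $r\ge1$, every ball of radius $r$ in $Q$ has at most $Cr^4\log^2n$ vertices. In particular, all degrees are at most $C\log^2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ternary tree has depth at least $j$ with probability at most $Ce^{-j^2/(Cn)}$ \cite{ADJ}. So we may assume its depth is at most $\sqrt n\log n$. In the unconditioned tree, the expected number of positions at depth $j$ and height $h$ is the probability that a walk with uniform steps in $\{-1,0,1\}$ is at $h$ at time $j$. Now apply Hoeffding's inequality. The conditioning costs only a power of $n$.

(2) Start the unconditioned tree at height $y\ge-1$. Let $G(y)$ be the expectation of
\[ \prod_{\rm nodes}\big(1+(h+3)^{-4}\big) \]
on the event that every node has height $h\ge0$. Then $G$ is the least nonnegative solution of $G(-1)=2/3$ and
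\[ G(y)=\tfrac23+\tfrac13\big(1+(y+3)^{-4}\big)\,G(y-1)\,G(y)\,G(y+1),\qquad y\ge0 . \]
Put $x=y+3$ and $F(y)=1-x^{-2}$. Then
\[ F(y-1)F(y)F(y+1)=1-\frac3{x^2-1}\le1-3x^{-2}-3x^{-4}, \]
so $F$ is a supersolution and $G\le1$. Take a union bound over the at most $n$ values of the minimum height $h_0$. It follows that
\[ \sum_{\rm nodes}(h-h_0+3)^{-4}\le\log^2n \]
is overwhelming.

The heights at any one vertex, and at the two ends of any edge of the closure that avoids the new vertices, differ by a bounded amount. The neighbors of the two new vertices have heights within a bounded amount of $h_0$. This proves (2) for balls about the root edge. The law of $Q$ is invariant under uniform rerooting, so a union bound over the $4n$ roots finishes the proof.
\end{proof}

\subsection{Convex hulls}

Let $\overline A$ be the smallest convex set containing a set $A$ of vertices. It is obtained by repeatedly adding vertices that have two neighbors in the current set. In the square grid this process can spread very far, but in a random diagram it cannot.

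\begin{lemma}\label{lem:hull}
It is overwhelming that every set $A$ satisfies $|\overline A|\le|A|\log^2n$, and that $\overline A$ lies within distance $\log^4n$ of $A$.
\end{lemma}

\begin{proof}
Each component of $\overline A$ is the hull of its intersection with $A$. So for the first statement we may assume that $\overline A$ is connected. Let $\ell=|A|\ge2$. We give weight $\rho$ to each quadrilateral, and weight $u=21/20$ to each vertex of $\overline A-A$. We will show that the pairs $(Q,A)$ have total weight at most $(Cn)^{C\ell}$.

\emph{Tangles.} A \emph{tangle} is a simple quadrangulation of a square with corners $x,a,x',c$. Tutte's formula says that $\sum_{m\ge1}a_mz^m=y(2-3y)$ when $z=y(1-y)^2$. Taking $y=1/3$, the tangles have total $\rho$--weight $\sum_{m\ge2}a_m\rho^{m-1}=1/4$.

Call a tangle \emph{slim} if no interior vertex is adjacent to both $x$ and $x'$. Every tangle is uniquely a stack of slim ones, so the slim tangles have $\rho$--weight $1/5$. A slim tangle is either a stack of at least two tangles that are slim in the other direction, or has no interior vertex adjacent to two corners. The first kind has $\rho$--weight $1/20$, so the second has $3/20$.

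Now include a factor $u$ for each interior vertex in the hull of the four corners. The total weight $\tau$ of slim tangles becomes the least positive solution of
\[ \tau=\frac3{20}+\frac{u\tau^2}{1-u\tau}. \]
The value $0.22$ is a supersolution, so $\lambda=u\tau<1/4$.

\emph{Building the hull.} We grow a plane graph $G\subset Q$, starting from the vertices $A$ and no edges. Some faces of $G$ will be \emph{sealed}.

Suppose that at a corner $xax'$ of an unsealed face there is a vertex $c\notin G$, such that the cycle $xax'c$ cuts off a disc with no part of $G$ inside. Choose the smallest such disc, add $c$ and its two edges, and seal the disc. Call this a \emph{flip}. The sealed disc contains a slim tangle.

When no flip is possible, make an \emph{exceptional step} outside the sealed discs: add an edge between two vertices of $G$, or a new vertex with two edges to $G$. When neither is possible, stop. Then $G$ is connected, and $\overline A$ consists of the vertices of $G$ and the hulls inside the sealed discs.

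There are at most $C\ell$ exceptional steps. To see this, let $v$ and $e$ count the vertices and edges of $G$. The quantity $2v-e$ starts at $2\ell$, stays nonnegative, and changes only when a single edge is added. So at most $2\ell$ steps add a single edge. At most $\ell$ steps join two components. Call a face \emph{large} unless its boundary is connected and of length $4$. Since $2v-e\le2\ell$, Euler's formula shows that there are never more than $C\ell$ large faces. Flips preserve their number, and the two kinds of step just counted lower it by at most one. Every other exceptional step raises it, since otherwise a flip would have been possible. This proves the bound. Flips also preserve the total boundary length of the unsealed faces, so this length is at most $C\ell$.

\emph{Counting.} A flip replaces two consecutive sides of a boundary walk by two new ones, and flips that share no side commute. So flips form heaps of dimers on the boundary walks, in the sense of \cite{viennot}. A \emph{pyramid} is a heap with one maximal piece.

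Give each piece weight $\lambda$, and let $P(i,S)$ be the total weight of pyramids, including the empty one, with top at position $i$ and all positions in $S$. The standard recursion is
\[ P(i,S)^{-1}=1-\lambda\,P(i+1,S-\{i\})\,P(i-1,S-\{i,i+1\}), \]
where a factor is $1$ if its position is absent. By induction $P\le2$ at the end of a path. Hence $P\le1/(1-4\lambda)$ on a cycle.

Reorder the steps, postponing each flip until an exceptional step depends on it. An exceptional step is attached at two corners, so it is preceded by at most four pyramids. The flips left at the end form at most $C\ell$ pyramids. Thus $G$ is described by at most $C\ell$ exceptional steps and pyramids, each with at most $(C\ell)^2$ possible locations.

Finally, the fillings of an unsealed face of length $w$ have $\rho$--weight at most $C^w$. Indeed, joining a new vertex to every second boundary vertex turns a filling into a simple quadrangulation of the sphere, and $\sum a_m\rho^m<\infty$. With $4n$ choices of root, the total weight is at most $(Cn)^{C\ell}$, as claimed.

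It follows that some $A$ with connected hull has $|\overline A|>|A|\log^2n$ with probability at most
\[ \frac1{a_n\rho^n}\sum_{\ell\ge2}(Cn)^{C\ell}\,u^{\ell-\ell\log^2n}. \]
This proves the first statement.

For the second, give each vertex of $\overline A-A$ two \emph{parents}, which are neighbors present before it was added. Suppose $v\in\overline A$ is at distance more than $\log^4n$ from $A$. Let $S_j$ be the set of vertices reached from $v$ in at most $j$ parent steps. For $j\le\log^4n$, the set $S_j$ misses $A$, and so lies in the hull of $S_{j+1}-S_j$. By the first statement,
\[ |S_{j+1}|\ge(1+\log^{-2}n)|S_j| . \]
For large $n$, this gives more vertices than $Q$ has.
\end{proof}

\subsection{The recursion}

Put $X_N=\Vol_{N+1}$, with $X_N=0$ for $N\le2$. Let $b_j=(2j+1)t_j=\binom{3j}{j}$.

\begin{prop}\label{prop:recursion}
Let $(N_1,\dots,N_4)$ have sum $N-1$, with probability proportional to $b_{N_1}b_{N_2}b_{N_3}t_{N_4}$. There is a coupling
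\[ X_N=X^{(1)}+\dots+X^{(4)}+R_N \]
in which, given the $N_i$, the $X^{(i)}$ are independent and distributed as $X_{N_i}$. For all $p<\infty$ and $\varepsilon>0$, we have $\|R_N\|_p=O(N^{1/4+\varepsilon})$.
\end{prop}

\begin{proof}
Take the blossoming tree of Theorem~\ref{thm:schaeffer}, with $N$ edges and closure $Q$. An edge, with the stems at its two ends, divides the rest of the contour into four sequences of subtrees. These are the four branches at the corresponding node of the ternary tree, viewed as an unrooted 4--valent tree. A branch with $j$ nodes has $2j+1$ leaves.

Choose three distinct leaves uniformly, and split at their branch point. Number the branches so that the first three contain the chosen leaves. The chance of choosing a given node depends only on the sizes of its branches. So the sizes have the stated law, and given the sizes the branches are independent and uniform. Add a root stem to the $i$th sequence, and let $Q_i$ be its closure. Let $D,D_i$ be the corresponding diagrams, and put $X^{(i)}=\vol(D_i)$.

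Assume that the conclusions of Lemmas~\ref{lem:growth} and~\ref{lem:hull} hold for $Q$, and for each $Q_i$ with $N_i\ge N^{1/4}$. This is overwhelming, and $|R_N|\le CN$ always. So it suffices to prove $|R_N|\le N^{1/4}\log^CN$ under this assumption. The degree bound shows that these diagrams are hyperbolic for large $N$.

Perform the closing moves that lie entirely within the $i$th sequence. This gives a plane map $P_i$ contained in both $Q$ and $Q_i$. Color $Q_i$ so that the two colorings of $P_i$ agree; this does not affect its volume.

Consider the stems of the sequence that are not closed in $P_i$. Those read at the same height all end at the same vertex of $Q$. By Lemma~\ref{lem:growth}, there are thus at most $CN^{1/4}\log^4N$ of them. Each closed stem makes one quadrilateral. So all but $CN^{1/4}\log^4N$ quadrilaterals of $Q$ lie in $\bigcup P_i$, and all but that many quadrilaterals of $Q_i$ lie in $P_i$.

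Let $V$ be the set of vertices of $Q$ on the remaining quadrilaterals. Let $H$ be the hull of the set of vertices at distance more than $\log^4n$ from $V$. By Lemma~\ref{lem:hull}, $H$ misses $V$. Hence $H$ is the disjoint union of sets $H_i$ of interior vertices of the $P_i$. These sets are convex and have no edges between them, and $H_i$ has a copy in $D_i$. By Lemma~\ref{lem:growth}(2), at most $N^{1/4}\log^CN$ crossings lie in no $S(H_i)$.

The $D_i$ have $n+2$ crossings in total, so the copies miss at most $N^{1/4}\log^CN$ of these as well. Apply Theorem~\ref{thm:pieces}, omitting any non-hyperbolic $D_i$. With \eqref{eq:oct}, it gives
\[ \vol(D)\ge\sum_i\vol(D_i)-N^{1/4}\log^CN . \]

For the reverse inequality, make the same construction in each $Q_i$ with $N_i\ge N^{1/4}$. It gives a convex set $H_i'$ of interior vertices of $P_i$, with a copy $f_i$ in $D$. Theorem~\ref{thm:pieces}, applied to $D_i$, gives
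\[ \vol(D_i)\ge\sum_{s\in S(H_i')}o_D(f_i(s))-N^{1/4}\log^CN . \]
The sets $f_i(S(H_i'))$ are disjoint, and they contain all but $N^{1/4}\log^CN$ crossings of $D$. Summing over $i$ and using \eqref{eq:oct} completes the proof.
\end{proof}

\section{The central limit theorem}\label{sec:clt}

In this section, we complete the proof of Theorem~\ref{thm:clt}. We first show that the fluctuations are nondegenerate, and then solve the recursion.

\begin{lemma}\label{lem:variance}
There is $c>0$ such that $\Var\,\Vol_n\ge cn$ for all large $n$.
\end{lemma}

\begin{proof}
Fix $m$. A \emph{site} is a tangle with $m$ crossings, surrounded by a circular component that crosses each of its four ends once. In $Q$, it is a disc with an outer and an inner 4--cycle, joined by four edges.

The circle passes over two of the four ends and under the other two. So it lies on a Conway sphere around the tangle, and divides that sphere into two twice-punctured discs. By Adams \cite{adams}, these are isotopic to totally geodesic surfaces. Hence the volume is the sum of two terms, one depending only on the inside of the sphere and one only on the outside.

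For suitable $m$, the inside term is not constant on tangles with $m$ crossings. To see this, close up a site with a single crossing. If the tangle is a twist region, the twist number is bounded. If it consists of concentric circles around one crossing, the diagram is twist-reduced and has no bigons. By \cite{lackenby}, the first volume stays bounded as $m\to\infty$, while the second does not. Fix such an $m$.

Each outer vertex of a site has just one edge leading inward. So a 4--cycle that enters the interior of a site either lies in the interior or bounds one of the four quadrilaterals of the circle. Thus, for $n>2m+8$, distinct sites have disjoint interiors, and changing the tangle in one site does not change the set of sites.

Condition on everything except the tangles in those sites whose interiors miss the root edge. These tangles are then independent and uniform, and the volume is a constant plus a sum of one term for each. So $\Var\,\Vol_n$ is at least a positive constant times the expected number of such sites. We can insert a site in place of any crossing of a rooted diagram with $n-m-3$ crossings. Therefore this expected number is at least $(n-m-3)\,a_{n-m-3}/a_n$, which grows linearly.
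\end{proof}

Put $s(j)=j+1/3$, so that $\sum_is(N_i)=s(N)$. Define a probability distribution on $0\le j<N$ by
\[ p_N(j)=\frac{s(j)}{s(N)}\sum_i\mathbb P(N_i=j) . \]
Let $\bar p_N(j)$ be the probability distribution on the same set proportional to $(j+1)^{1/2}$.

Let $t(z)=\sum t_jz^j$ and $b(z)=\sum b_jz^j$. Then
\[ \sum_i\mathbb P(N_i=j)=\frac{3b_j\,[z^{N-1-j}]\,b^2t+t_j\,[z^{N-1-j}]\,b^3}{[z^{N-1}]\,b^3t}. \]
Both series have expansions in powers of $(1-z/\rho)^{1/2}$ at their only dominant singularity $\rho$, with leading exponents $0$ for $t$ and $-1/2$ for $b$. By singularity analysis \cite[Chapter VI]{FS}, after multiplication by $\rho^m$, the $m$th coefficients of $b$, $b^2t$ and $b^3t$ are positive constants times $m^{-1/2}$, $1$ and $m^{1/2}$, with relative error $O(m^{-1/2})$. Those of $t$ and $b^3$ are $O(m^{-3/2})$ and $O(m^{1/2})$. For $b$ the relative error is in fact $O(m^{-1})$. It follows that
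\begin{equation}\label{eq:kernel}
|p_N(j)-\bar p_N(j)|\le\frac CN\Big((j+1)^{-1/2}+(N-j)^{-1/2}\Big).
\end{equation}
In particular, for $\vartheta>1$,
\begin{equation}\label{eq:contract}
\E\sum_i(N_i/N)^\vartheta\longrightarrow\frac3{2\vartheta+1}.
\end{equation}

\begin{lemma}\label{lem:renewal}
Let $0<\kappa<1$, let $\delta_N$ be a real sequence, and put $K_N=1+\max_{j\le N}|\delta_j|$. Suppose
\[ \delta_N=\sum_jp_N(j)\delta_j+O(N^{-\kappa}K_N). \]
Then $\delta_N=\delta+O(N^{-\kappa})$ for some constant $\delta$.
\end{lemma}

\begin{proof}
Let $\bar\delta_N=\sum_j\bar p_N(j)\delta_j$ and $\kappa'=\min(\kappa,1/2)$. By \eqref{eq:kernel}, $\delta_N-\bar\delta_N=O(N^{-\kappa'}K_N)$. Also,
\[ |\bar\delta_{N+1}-\bar\delta_N|\le\frac CN|\delta_N-\bar\delta_N| . \]
Summing from a large $N_0$ gives $K_N\le K_{N_0}+O(N_0^{-\kappa'})K_N$. So $K_N$ is bounded, and $\delta_N=\delta+O(N^{-\kappa'})$ for some $\delta$.

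If $\kappa>1/2$, apply \eqref{eq:kernel} again to $\delta_j-\delta=O((j+1)^{-1/2})$. This improves the first estimate to $\delta_N-\bar\delta_N=O(N^{-\kappa}+N^{-1}\log N)$. Summing once more gives the result.
\end{proof}

\begin{named}{Theorem~\ref{thm:clt}}
There are constants $\mu,\sigma>0$ such that $\E\Vol_n=\mu n+O(n^{1/4+\varepsilon})$ and $\Var\,\Vol_n=\sigma^2n+O(n^{3/4+\varepsilon})$ for every $\varepsilon>0$. Moreover, $(\Vol_n-\mu n)/(\sigma\sqrt n)$ converges to a standard Gaussian, in distribution and with all moments.
\end{named}

\begin{proof}
Fix $\gamma=1/4+\varepsilon<1/2$. Take expectations in Proposition~\ref{prop:recursion}, and apply Lemma~\ref{lem:renewal} to $\E X_N/s(N)$ with $\kappa=1-\gamma$. This gives $\E X_N=\mu s(N)+O(N^\gamma)$.

Put $W_N=X_N-\mu s(N)$, and center the $X^{(i)}$ in the same way. Then
\begin{equation}\label{eq:centered}
W_N=W^{(1)}+\dots+W^{(4)}+R_N .
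\end{equation}
Given the $N_i$, the four terms are independent, with means $O(N^\gamma)$. Square \eqref{eq:centered}, and bound the terms involving $R_N$ by the Cauchy--Schwarz inequality. This shows that $\E W_N^2/s(N)$ satisfies the hypothesis of Lemma~\ref{lem:renewal} with $\kappa=1/2-\gamma$. Hence $\E W_N^2=\sigma^2N+O(N^{1/2+\gamma})$, and the same holds for the variance. By Lemma~\ref{lem:variance}, $\sigma>0$.

Next, we show by induction on the integer $p\ge3$ that $w_N=\E|W_N|^p/s(N)^{p/2}$ is bounded. In the expansion of $\E(\sum_i|W^{(i)}|)^p$, the mixed terms involve only lower moments, so they are $O(N^{p/2})$. By \eqref{eq:contract} and \eqref{eq:centered},
\[ w_N^{1/p}\le\Big(\big(\tfrac34+o(1)\big)\max_{j<N}w_j+O(1)\Big)^{1/p}+o(1), \]
which gives boundedness.

Let $\chi_N$ be the characteristic function of $W_N/\sqrt{s(N)}$, let $g(t)=e^{-\sigma^2t^2/2}$, and put
\[ \Lambda=\sup_{t\ne0}\ |t|^{-3}\limsup_{N\to\infty}|\chi_N(t)-g(t)| . \]
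The moment estimates and Taylor's theorem show that $\Lambda<\infty$, and that the $\chi_N$ are equicontinuous. With $t_i=t\sqrt{s(N_i)/s(N)}$, we have $g(t)=\prod_ig(t_i)$. So \eqref{eq:centered} gives
\[ |\chi_N(t)-g(t)|\le\E\sum_i|\chi_{N_i}(t_i)-g(t_i)|+o(1). \]
Terms with $N_i$ bounded are negligible, since then $t_i\to0$. By equicontinuity and \eqref{eq:contract} with $\vartheta=3/2$, the right side is at most $\frac34\Lambda|t|^3+o(1)$. Thus $\Lambda=0$, which proves convergence in distribution.

All moments are bounded, so they converge as well. Finally, volumes are nonnegative and the Gaussian limit is nondegenerate, so $\mu>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adams} C.~Adams, \emph{Thrice-punctured spheres in hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. \textbf{287} (1985).

\bibitem{ABA} L.~Addario-Berry and M.~Albenque, \emph{The scaling limit of random simple triangulations and random simple quadrangulations}, Ann. Probab. \textbf{45} (2017).

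\bibitem{ADJ} L.~Addario-Berry, L.~Devroye and S.~Janson, \emph{Sub-Gaussian tail bounds for the width and height of conditioned Galton--Watson trees}, Ann. Probab. \textbf{41} (2013).

\bibitem{agol} I.~Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. \textbf{4} (2000).

\bibitem{AST} I.~Agol, P.~Storm and W.~Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{aldous} D.~Aldous, \emph{Recursive self-similarity for random trees, random triangulations and Brownian excursion}, Ann. Probab. \textbf{22} (1994).

\bibitem{baker} C.~Baker, M.~Cohen, H.~Dam, R.~Felber, N.~Madras, R.~Saha and D.~Thackrah, \emph{A central limit theorem for the signatures of 2-bridge knots}, arXiv:2604.21107.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{brock} J.~Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. \textbf{16} (2003).

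\bibitem{ckp} A.~Champanerkar, I.~Kofman and J.~Purcell, \emph{Geometrically and diagrammatically maximal knots}, J. Lond. Math. Soc. \textbf{94} (2016); arXiv:1411.7915.

\bibitem{ckp2} A.~Champanerkar, I.~Kofman and J.~Purcell, \emph{Geometry of biperiodic alternating links}, J. Lond. Math. Soc. \textbf{99} (2019); arXiv:1802.05343.

\bibitem{EZ} C.~Even-Zohar, \emph{Models of random knots}, J. Appl. Comput. Topol. \textbf{1} (2017); arXiv:1711.10470.

\bibitem{FS} P.~Flajolet and R.~Sedgewick, \emph{Analytic combinatorics}, Cambridge University Press, 2009.

\bibitem{KM} S.~Kojima and G.~McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018).

\bibitem{lackenby:word} M.~Lackenby, \emph{Word hyperbolic Dehn surgery}, Invent. Math. \textbf{140} (2000).

\bibitem{lackenby} M.~Lackenby, \emph{The volume of hyperbolic alternating link complements}, with an appendix by I.~Agol and D.~Thurston, Proc. London Math. Soc. \textbf{88} (2004).

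\bibitem{polyhedra} W.~Menasco, \emph{Polyhedra representation of link complements}, Contemp. Math. \textbf{20} (1983).

\bibitem{menasco} W.~Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology \textbf{23} (1984).

\bibitem{NR} R.~Neininger and L.~R\"uschendorf, \emph{A general limit theorem for recursive algorithms and combinatorial structures}, Ann. Appl. Probab. \textbf{14} (2004).

\bibitem{obeidin} M.~Obeidin, \emph{Volumes of random alternating link diagrams}, arXiv:1611.04944.

\bibitem{schaeffer} G.~Schaeffer, \emph{Conjugaison d'arbres et cartes combinatoires al\'eatoires}, Ph.D. thesis, Universit\'e Bordeaux I, 1998.

\bibitem{thurston} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{stretch} W.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

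\bibitem{tutte} W.~Tutte, \emph{A census of planar maps}, Canad. J. Math. \textbf{15} (1963).

\bibitem{viaggi} G.~Viaggi, \emph{Volumes of random 3-manifolds}, J. Topol. \textbf{14} (2021).

\bibitem{viennot} G.~Viennot, \emph{Heaps of pieces, I: basic definitions and combinatorial lemmas}, Lecture Notes in Math. \textbf{1234}, Springer, 1986.

\bibitem{whitney} H.~Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.

\bibitem{wise} D.~Wise, \emph{Subgroup separability of the figure 8 knot group}, Topology \textbf{45} (2006).

\end{thebibliography}

\end{document}
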